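\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ram}{\operatorname{ram}}
\newcommand{\ind}{\operatorname{ind}}

\title{Brauer classes not split by varieties of bounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

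\begin{abstract}
We prove that smooth projective varieties with bounded mod $p$ Betti numbers cannot split all Brauer classes of period $p$. In a fixed dimension, the Betti numbers may have to grow like a power of the index. The reason is a general fact about rational points. Over an iterated Laurent series field with algebraically closed residue field, any variety of dimension $d$ and total mod $p$ Betti number $b$ acquires a point after a prime-to-$p$ extension followed by an abelian $p$-extension with fewer than $12(d+1)^2\log_2(2b)$ generators, however many variables the field has.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field, and let $p$ be a prime invertible in $F$. In this paper a \emph{variety} over $F$ is a non-empty separated $F$-scheme of finite type. A smooth integral variety $X$ \emph{splits} a class $\alpha\in\Br(F)$ if $\alpha$ dies in $\Br(F(X))$. We measure the topological complexity of a variety by its total mod $p$ Betti number
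\[
b_p(X)\coloneqq\sum_{i\geqslant 0}\dim_{\F_p}H^i_{\text{\'et}}(X_{\overline F},\F_p).
\]
Clark and Saltman asked whether a single topological type, that of curves of genus one, suffices to split all Brauer classes. Reichstein and Scavia \cite{RS} showed that it does not. This leaves open whether some other topological type, or finitely many of them, could take its place.

\begin{question}\label{question}
Is there a constant $b=b(p)$ such that every Brauer class of period $p$, over every field of characteristic different from $p$, is split by a smooth projective variety $X$ with $b_p(X)\leqslant b$?
\end{question}

The following results bear on Question~\ref{question}.
\begin{itemize}
\item Genus one curves split all classes of index at most $5$, by de Jong and Ho \cite{dJH}, and all classes over number fields, by Antieau, Auel and Scavia \cite{AAS}. For cyclic classes see also \cite{AA}.
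\item Every Brauer class is split by a curve and, by Ho and Lieblich \cite{HL}, by a torsor under an abelian variety. The genus and the dimension in these constructions grow with the index.
\item If a smooth projective variety $X$ splits $\alpha$, then $\ind(\alpha)$ divides the Euler characteristic of $X$, which is the degree of a zero-cycle. So Question~\ref{question} is really about varieties of Euler characteristic zero.
\item Torsors under abelian varieties of a fixed dimension do not suffice \cite{RS}. The proof depends on the group law, through the Galois action on torsion points. For related work on algebraic groups, see \cite{ORS}.
\end{itemize}

We answer Question~\ref{question} in the negative, with no assumption on the geometry of $X$. Set
\[
N_p(X)\coloneqq 12\,(\dim X+1)^2\,\log_2\bigl(2\,b_p(X)\bigr).
\]
As usual, $(u,v)_p$ is the class of the symbol algebra of degree $p$, taken with respect to a fixed primitive $p$th root of unity.

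\begin{thm}\label{thm-brauer}
Let $k$ be a field of characteristic different from $p$ containing a primitive $p$th root of unity. Let $F=k(\!(t_1)\!)\cdots(\!(t_{2r})\!)$, and let
\[
\alpha_r=(t_1,t_2)_p+\dots+(t_{2r-1},t_{2r})_p\in\Br(F),
\]
a class of period $p$ and index $p^r$. For every smooth integral $F$-variety $X$,
\[
\ind\bigl((\alpha_r)_{F(X)}\bigr)>p^{\,r-N_p(X)}.
\]
In particular, if $X$ has dimension $d$ and splits $\alpha_r$, then
\[
b_p(X)>\tfrac12\cdot 2^{\,r/(12(d+1)^2)}.
\]
\end{thm}

Exponential growth in $r$ is the correct order for each $d$: the projective space of dimension $d$ over a splitting field of degree $p^r$, viewed over $F$, has $b_p=(d+1)p^r$. A projective variety satisfies $\dim X+1\leqslant b_p(X)$, because the powers of an ample class are non-zero in $\Q_p$-cohomology. Thus the dimension can be eliminated from the statement.

\begin{cor}\label{cor-main}
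If $r\geqslant 12b^2\log_2(2b)$, then no smooth projective variety $X$ with $b_p(X)\leqslant b$ splits $\alpha_r$.
\end{cor}

The classes $\alpha_r$ are those of \cite{RS}. The key step there is that a torsor under an abelian variety has a point over an extension whose Galois group has bounded $p$-rank. Our main result is that, over iterated Laurent series fields, this holds for \emph{every} variety. The variety need not be smooth, proper or irreducible, and the bound does not involve the number of variables.

\begin{thm}\label{thm-points}
Let $k$ be an algebraically closed field of characteristic different from $p$, let $F=k(\!(t_1)\!)\cdots(\!(t_n)\!)$ with $n\geqslant1$, and let $X$ be a variety over $F$. There are a finite extension $F'/F$ of degree prime to $p$ and a finite abelian $p$-extension $L/F'$ such that $X(L)\neq\emptyset$ and $\Gal(L/F')$ is generated by fewer than $N_p(X)$ elements.
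\end{thm}

Since no Brauer class appears in this statement, the method applies equally to Galois cohomology in higher degrees, and it can be iterated. We write $(t)\in H^1(F,\F_p)$ for the Kummer class of $t\in F^\times$.

\begin{thm}\label{thm-towers}
Let $k$ be as in Theorem~\ref{thm-brauer}, let $i\geqslant2$, let $F=k(\!(t_1)\!)\cdots(\!(t_{ir})\!)$, and let
\begin{equation}\label{eq-beta}
\beta=\sum_{j=0}^{r-1}(t_{ij+1})\cup\dots\cup(t_{ij+i})\in H^i(F,\F_p).
\end{equation}
Let $F=E_0\subset E_1\subset\dots\subset E_m$ be fields, where $E_j$ is the function field of a smooth integral variety $X_j$ over $E_{j-1}$. If $\beta$ vanishes over $E_m$, then $r<N_p(X_1)+\dots+N_p(X_m)$.
\end{thm}

Here is an outline of the argument. After a prime-to-$p$ extension, the absolute Galois group of $F$ is $\Gamma\cong\Z_p^n$. Suppose that every valued field over which $X$ has a point is ramified over $F$ in at least $\rho$ independent directions. We choose generic elements $u_1,\dots,u_\rho$ in the augmentation ideal of a group algebra of $\Gamma$. Let $h_m$ be the total dimension of the cohomology of $X$ with coefficients in the Koszul complex of $u_1,\dots,u_m$ acting on the functions on $\Gamma$. Then $h_0=b_p(X)$, and a transfer argument gives $h_m\geqslant 2^m$. On the other hand, the generators of the exterior algebra act on the Koszul complex by maps which are locally null-homotopic on a suitable model of $X$, so any product of $2d+1$ of them acts as zero on cohomology. By Sperner's theorem, this forces $h_m/2^m$ to drop by half every $3(2d+1)^2$ steps. Comparing the two estimates bounds $\rho$.

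When $X$ is the twist of a $k$-variety by an action of a finite abelian group, Theorem~\ref{thm-points} is a statement about stabilizers of a familiar kind. Results of that kind go back to Mann and Su \cite{MS} and to the work around Carlsson's rank conjecture \cite{Carlsson, AP, ABIM}, and we claim nothing new in that case. A general $X$ degenerates, and $\Gamma$ may act on its cohomology through an infinite group, so there is no finite group action to which those results apply. We do borrow two ideas from that subject. The generic elements $u_j$ are modelled on Carlson's shifted subgroups \cite{Carlson}, and the passage from local vanishing to nilpotence is Quillen's \cite{Quillen}.

For torsors under $g$-dimensional abelian varieties our bound on $r$ is cubic in $g$, so it is weaker than the quadratic bound of \cite{RS}. We do not know whether the factor $(\dim X+1)^2$ is needed. Our method says nothing about whether genus one curves split all cyclic classes or all classes of prime index.

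\section{Points over valued fields}\label{sec-valued}

In this section we reduce the search for closed points to a search for valuations; see Proposition~\ref{prop-closed-point}. Our reference for valuation theory is \cite{EP}. All valuations are written $v$, the value group of $F$ is written $vF$, and all residue characteristics are different from $p$. For an extension $E/F$ of valued fields, put
\[
\ram(E/F)\coloneqq\dim_{\F_p}\operatorname{Ker}(vF/p\to vE/p).
\]
For a tower $F\subset E\subset E'$ we have
\begin{equation}\label{eq-tower}
\ram(E/F)\leqslant\ram(E'/F)\leqslant\ram(E'/E)+\ram(E/F).
\end{equation}

\begin{defin}
A valued field is \emph{admissible} if it is henselian, its residue field is algebraically closed, its value group is non-zero of finite rational rank, and the degree of each of its finite extensions is a power of $p$.
\end{defin}

\begin{lemma}\label{lem-admissible}
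\begin{enumerate}
\item Let $F$ be admissible. Then $F$ is perfect and contains $\mu_{p^\infty}$, the group $vF$ is a $\Z_{(p)}$-module, $F^\times/F^{\times p}\cong vF/p$, and the absolute Galois group of $F$ is isomorphic to $\Z_p^n$, where $n=\dim_{\F_p} vF/p$. Every finite extension $L/F$ is tame, $L$ is admissible, and the minimal number of generators of $\Gal(L/F)$ is $\ram(L/F)$.
\item Every valued field $E$ whose value group is non-zero of finite rational rank has an admissible algebraic extension $\widetilde E$ such that $vE/p\to v\widetilde E/p$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every polynomial over $F$ of degree prime to $p$ has a root. Hence $F$ is perfect and $vF$ is divisible by all primes other than $p$. By Hensel's lemma, $\mu_{p^\infty}\subset F$ and all units are $p$th powers. The defect of a finite extension is a power of the residue characteristic exponent, by Ostrowski's lemma, so all finite extensions are totally and tamely ramified. The absolute Galois group is therefore $\Hom((\Q\otimes vF)/vF,\mu_{p^\infty})\cong\Z_p^n$. The last assertion is Kummer theory.

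(2) Take a strict henselization of $E$, and then a $p$-closure of it \cite[Proposition 101.16]{EKM}. The first step does not change the value group, and the second is a union of finite extensions of degree prime to $p$. The resulting residue field is separably closed. It is also perfect, because any finite extension of it lifts to an extension of $\widetilde E$ of the same degree.
\end{proof}

We call $\widetilde E$ an \emph{admissible closure} of $E$.

We shall use the following form of the Ax--Kochen--Ershov principle, due in this generality to Kuhlmann \cite[Theorem 1.4]{Kuhlmann}. Let $E_1\subset E$ be henselian valued fields all of whose finite extensions are tame. If the value group and the residue field of $E_1$ are existentially closed in those of $E$, then $E_1$ is existentially closed in $E$. In particular, if $E_1\subset E$ are admissible and $vE_1=vE$, then every $E_1$-variety with an $E$-point has an $E_1$-point.

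\begin{prop}\label{prop-closed-point}
Let $E/F$ be an extension of admissible fields of finite transcendence degree $e$, and let $X$ be an $F$-variety with $X(E)\neq\emptyset$. Then $X(L)\neq\emptyset$ for some finite extension $L/F$ with $\ram(L/F)\leqslant\ram(E/F)+e$.
\end{prop}

\begin{proof}
We may assume that $X$ is affine, and we use induction on $e$. If $e=0$, take $L\subset E$. Let $e>0$, and choose an intermediate field $E_1$, algebraically closed in $E$, over which $E$ has transcendence degree one.

The field $E_1$ is admissible. Indeed, it is henselian and perfect because $E$ is. Hence its finite extensions are linearly disjoint from $E$, and so have $p$-power degree. Its residue field is then perfect, and it is separably closed by Hensel's lemma in $E$. Moreover, $E_1^\times/E_1^{\times p}\to E^\times/E^{\times p}$ is injective, so $vE/vE_1$ is torsion-free by Lemma~\ref{lem-admissible}(1).

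It suffices to show that $X$ has a point over a finite cyclic extension $E_2$ of $E_1$. For then $\ram(E_2/F)\leqslant\ram(E/F)+1$ by \eqref{eq-tower}, and the induction hypothesis applies to $E_2$. If $vE=vE_1$, we can take $E_2=E_1$ by the principle recalled above.

Suppose that $vE\neq vE_1$. Choose a finitely generated subextension $M/E_1$ of $E$ with $X(M)\neq\emptyset$ and $vM\neq vE_1$. If $y_0\in M$ has value outside $vE_1$, then $E_1(y_0)$ has value group $vE_1\oplus\Z v(y_0)$ and the same residue field as $E_1$, and $M$ is finite over it. So the torsion-free group $vM/vE_1$ is infinite cyclic. Let $y\in M$ be such that $v(y)$ generates it. The extension of henselizations $M^h/E_1(y)^h$ is finite and changes neither the value group nor the residue field. By Ostrowski's lemma its degree is prime to $p$.

The ordered set $\Q\otimes vE_1$ is dense and has no endpoints. Hence for each finite subset $S$ of it there is $\gamma_S\in(\Q\otimes vE_1)\setminus S$ which lies on the same side as $v(y)$ of each element of $S$. Choose a $p$-power radical $c_S$ of an element of $E_1$ with $v(c_S)=\gamma_S$. The extension $E_S\coloneqq E_1(c_S)$ is cyclic over $E_1$. Let $E^*$ be the ultraproduct of the $E_S$, for an ultrafilter which contains $\{S: \gamma\in S\}$ for every $\gamma$. Then $E^*$ is henselian, and every polynomial over $E^*$ of degree prime to $p$ has a root.

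The value of $y^*\coloneqq(c_S)_S\in E^*$ defines the same cut in $\Q\otimes vE_1$ as $v(y)$. Therefore $y\mapsto y^*$ defines an embedding of valued fields $E_1(y)\to E^*$, and it extends to $E_1(y)^h$. The $E^*$-algebra $M^h\otimes_{E_1(y)^h}E^*$ has dimension prime to $p$. One of its residue fields has degree prime to $p$ over $E^*$, and so equals $E^*$. Thus $M$ embeds in $E^*$ over $E_1$, and $X(E^*)\neq\emptyset$. By \L o\'s's theorem, $X(E_S)\neq\emptyset$ for some $S$.
\end{proof}

\section{Models over the valuation ring}\label{sec-models}

In this section and the next, $F$ is an admissible field with valuation ring $O$, and $X$ is an $F$-variety of dimension $d$. We set
\[
\rho=\rho(X)\coloneqq\min\{\ram(E/F): E/F \text{ an extension of valued fields},\ X(E)\neq\emptyset\}.
\]
By \eqref{eq-tower}, the minimum is attained by a valuation on the residue field of some point of $X$. We now translate this invariant into a local property of a compactification of $X$.

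Since the valuation has finite rank, $F=O[1/\pi]$ for some $\pi$, and $X$ is of finite type over $O$. A \emph{model} of $X$ is a proper $O$-scheme $\cX$ which contains $X$ as the complement of an effective Cartier divisor. Models exist: apply Nagata's theorem, which holds over any quasi-compact and quasi-separated base \cite[Theorem 4.1]{Conrad}, and blow up a finitely generated ideal defining the boundary.

The variety $X$ is schematically dense in every model. Under a morphism of models the preimage of $X$ is $X$, so a boundary divisor pulls back to a boundary divisor. Any two models are dominated by a third, the schematic closure of $X$ in their product. The closed fiber $\cX_0$ of a model is proper over the algebraically closed residue field of $O$, and $\dim\cX_0\leqslant d$ by \cite[Lemme 14.3.10]{EGA}.

For $z\in\cX_0$ we write $f$ for a local equation of the boundary at $z$, and $\cO^{\mathrm{sh}}_{\cX,z}$ for a strict henselization of the local ring.

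\begin{prop}\label{prop-model}
There is a model $\cX$ with the following property. For every $z\in\cX_0$ there are $a_1,\dots,a_\rho\in F^\times$, linearly independent in $F^\times/F^{\times p}$, which are $p$th powers in $\cO^{\mathrm{sh}}_{\cX,z}[1/f]$.
\end{prop}

The proof uses the description of the local rings of relative Riemann--Zariski spaces; compare \cite{Temkin}. We give the short argument in full.

\begin{proof}
Call $z\in\cX_0$ \emph{good} if there are $a_1,\dots,a_\rho\in F^\times$, independent modulo $p$th powers, such that $a_j=w_jg_j^p$ with $w_j\in\cO_{\cX,z}^\times$ and $g_j\in\cO_{\cX,z}[1/f]$. Units are $p$th powers in the strict henselization, so it is enough to find a model in which all points of the closed fiber are good.

The good points form an open subset of $\cX_0$, and a point lying over a good point is good. Suppose that no model works. Then the sets of points which are not good form a cofiltered system of non-empty spaces. In the constructible topology these spaces are compact Hausdorff and the transition maps are continuous. So there is a compatible family $(z_\cX)$ of points which are not good. Let $B$ be the direct limit of the rings $\cO_{\cX,z_\cX}$. It is a local ring, the map $O\to B$ is local, and $f$ is a non-zero-divisor in the maximal ideal of $B$.

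Every finitely generated ideal of $B$ containing a power of $f$ is principal. Indeed, it comes from an ideal sheaf of finite type on some model which is the unit ideal on $X$, and the blow-up of this sheaf is again a model. Recall also that in a local ring a principal ideal $(a,a')$ is generated by $a$ or by $a'$.

Let $J=\bigcap_m f^mB$. It is a proper ideal of both $B$ and $B[1/f]$. If $a\in B\setminus J$, choose $m$ with $a\notin f^mB$. Then $(a,f^m)=(a)$, so $a$ divides $f^m$. It follows that $B[1/f]$ is local with maximal ideal $J$. It also follows that for $a,a'\in B\setminus J$ the ideal $(a,a')$ contains a power of $f$, so that one of $a,a'$ divides the other. Thus $B/J$ is a valuation ring of the field $E\coloneqq B[1/f]/J$. It dominates $O$, and its preimage in $B[1/f]$ is $B$.

The morphism $\Spec B[1/f]\to X$ shows that $X(E)\neq\emptyset$, whence $\ram(E/F)\geqslant\rho$. Choose $a_1,\dots,a_\rho\in F^\times$, independent modulo $p$th powers, whose values lie in $p\cdot vE$. Choose $g_j\in B[1/f]^\times$ whose image in $E$ has value $v(a_j)/p$. Then $w_j\coloneqq a_jg_j^{-p}$ is a unit of $B$. These finitely many relations hold on some model $\cX$, and there $z_\cX$ is good. This is a contradiction.
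\end{proof}

\section{Cohomology with coefficients in Koszul complexes}\label{sec-koszul}

We keep the notation of Section~\ref{sec-models}. Everything in the introduction will follow from the next estimate.

\begin{prop}\label{prop-main}
We have $\rho(X)<3(2d+1)^2\log_2\bigl(2\,b_p(X)\bigr)$.
\end{prop}

Let $\Gamma\cong\Z_p^n$ be the absolute Galois group of $F$, with basis $\gamma_1,\dots,\gamma_n$. We identify $F^\times/F^{\times p}$ with the space $\Hom(\Gamma,\F_p)$ of continuous characters. Note that $\rho\leqslant n$.

If $\chi_1,\dots,\chi_\rho$ are linearly independent characters, then
\begin{equation}\label{eq-generic}
\det\Bigl(\sum_{l=1}^n c_{jl}\,\chi_a(\gamma_l)\Bigr)_{1\leqslant j,a\leqslant\rho}
\end{equation}
is a non-zero polynomial over $\F_p$ in the variables $c_{jl}$. There are only finitely many such tuples of characters. We may therefore choose a finite extension $\F$ of $\F_p$, with ring of Witt vectors $W$, and elements $c_{jl}\in W$ such that \emph{all} the determinants \eqref{eq-generic} are non-zero in $\F$. Put
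\[
u_j\coloneqq\sum_{l=1}^n c_{jl}(\gamma_l-1)\in W[\Gamma],\qquad 1\leqslant j\leqslant\rho.
\]

For $s\geqslant 1$, let $I_s$ be the discrete $\Gamma$-module of locally constant functions $\Gamma\to W/p^s$, with $(\gamma\varphi)(\sigma)=\varphi(\sigma\gamma)$. Since $\Gamma$ is abelian, the $u_j$ act on $I_s$ by commuting $\Gamma$-equivariant endomorphisms. For $0\leqslant m\leqslant\rho$ we form the Koszul complex
\[
K_{m,s}\coloneqq\Lambda(e_1,\dots,e_m)\otimes_W I_s,\qquad \delta=\sum_{j=1}^m e_j\otimes u_j,
\]
where $\Lambda(e_1,\dots,e_m)$ is the exterior algebra over $W$ on generators of degree one. This is a bounded complex of discrete $\Gamma$-modules, and so it defines a complex of \'etale sheaves on every $F$-scheme. We abbreviate $K_m\coloneqq K_{m,1}$ and set
\[
h_m\coloneqq\dim_\F H^*(X,K_m),
\]
where $H^*$ denotes total \'etale hypercohomology. The module $I_1$ is the direct limit of the pushforwards of $\F$ from the finite extensions of $F$. Hence $H^*(X,I_1)=H^*(X_{\overline F},\F)$, that is,
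\begin{equation}\label{eq-h0}
h_0=b_p(X).
\end{equation}
In particular all the $h_m$ are finite.

\begin{lemma}\label{lem-lower}
We have $h_m\geqslant 2^m$ for $0\leqslant m\leqslant\rho$.
\end{lemma}

\begin{proof}
The module $I_s$ has no higher $\Gamma$-cohomology. Its invariants are the constant functions, which the $u_j$ kill. So $H^*(F,K_{m,s})$ is a free $W/p^s$-module of rank $2^m$. Fix a closed point $x\in X$, of degree $p^a$. The composite
\[
H^*(F,K_{m,s})\to H^*(X,K_{m,s})\to H^*(F(x),K_{m,s})\xrightarrow{\operatorname{cor}}H^*(F,K_{m,s})
\]
is multiplication by $p^a$. Therefore the $W$-module $H^*(X,K_{m,s})$ has length at least $(s-a)2^m$. The filtration of $K_{m,s}$ by powers of $p$ has $s$ graded pieces, each isomorphic to $K_m$, so this length is at most $sh_m$. Now let $s\to\infty$.
\end{proof}

For $1\leqslant i\leqslant m$, left multiplication by $e_i$ anticommutes with $\delta$, and so defines a morphism of complexes $e_i\colon K_m\to K_m[1]$.

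\begin{lemma}\label{lem-homotopy}
Let $a_1,\dots,a_\rho\in F^\times$ be linearly independent modulo $p$th powers. Over the field $F(a_1^{1/p},\dots,a_\rho^{1/p})$, each of the morphisms $e_i\colon K_m\to K_m[1]$ is null-homotopic.
\end{lemma}

\begin{proof}
Let $\chi_1,\dots,\chi_\rho$ be the corresponding characters. The absolute Galois group $\Gamma'$ of the field in question is the intersection of their kernels. Let $M_a$ be the operator of multiplication by the function $\chi_a$ on $I_1$. For $\gamma\in\Gamma$ we have
\[
\gamma M_a-M_a\gamma=\chi_a(\gamma)\,\gamma .
\]
Thus $M_a$ is $\Gamma'$-equivariant, and
\[
u_jM_a-M_au_j=J_{ja},\qquad\text{where}\quad J_{ja}\coloneqq\sum_{l=1}^n c_{jl}\,\chi_a(\gamma_l)\,\gamma_l.
\]
The completed group algebra $\F[\![\Gamma]\!]$ is a commutative local ring, and it acts on $I_1$. The determinant of the matrix $J=(J_{ja})$ reduces to \eqref{eq-generic} modulo the maximal ideal, so $J$ is invertible. The operators $D_i\coloneqq\sum_a(J^{-1})_{ai}M_a$ are $\Gamma'$-equivariant, and $u_jD_i-D_iu_j$ is the identity for $j=i$ and zero for $j\neq i$. Hence
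\[
\delta\circ(1\otimes D_i)-(1\otimes D_i)\circ\delta=e_i\otimes1
\]
on $K_m$, which is the required homotopy.
\end{proof}

\begin{lemma}\label{lem-nilpotent}
Any product of $2d+1$ of the operators $e_1,\dots,e_m$ is zero on $H^*(X,K_m)$.
\end{lemma}

\begin{proof}
Let $\cX$ be a model as in Proposition~\ref{prop-model}, let $\iota\colon X\to\cX$ be the inclusion, and let $\mathcal K$ be the restriction of $R\iota_*K_m$ to $\cX_0$. Since $O$ is henselian, proper base change \cite[Expos\'e XII]{SGA4} gives $H^*(X,K_m)=H^*(\cX_0,\mathcal K)$. We obtain a spectral sequence
\[
E_2^{a,c}=H^a(\cX_0,\mathcal H^c(\mathcal K))\Longrightarrow H^{a+c}(X,K_m).
\]
The scheme $\cX_0$ has dimension at most $d$ over an algebraically closed field, so $E_2^{a,c}=0$ unless $0\leqslant a\leqslant2d$; see \cite[Expos\'e X]{SGA4}.

The stalk of $\mathcal H^c(\mathcal K)$ at a geometric point over $z$ is $H^c(\Spec\cO^{\mathrm{sh}}_{\cX,z}[1/f],K_m)$. By the choice of $\cX$, the $F$-algebra $\cO^{\mathrm{sh}}_{\cX,z}[1/f]$ contains a field as in Lemma~\ref{lem-homotopy}. So each $e_i$ acts as zero on this stalk, hence on the sheaves $\mathcal H^c(\mathcal K)$, and hence on $E_2$ and $E_\infty$. It follows that $e_i$ maps the $a$th step of the filtration on $H^*(X,K_m)$ into the $(a+1)$st step. The step with index $2d+1$ is zero.
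\end{proof}

The next lemma says that a module killed by a small power of the maximal ideal can only occupy a small part of a free module over an exterior algebra. Bounds of this type are known for commutative Artinian rings under the name of Dilworth numbers \cite{Watanabe}.

\begin{lemma}\label{lem-sperner}
Let $\Lambda$ be the exterior algebra on $q$ generators over a field, and let $\mathfrak m$ be its maximal ideal. If $H$ is a subquotient of the left module $\Lambda^{\oplus h}$ and $\mathfrak m^DH=0$, then
\[
\dim H\leqslant D\,h\binom{q}{\lfloor q/2\rfloor}.
\]
\end{lemma}

\begin{proof}
Write $w$ for the binomial coefficient. We first show that every left ideal $N\subset\Lambda$ is generated by at most $w$ elements. The monomials $e_S$, for $S\subset\{1,\dots,q\}$, form a basis of $\Lambda$. Order them by the integers $\sum_{i\in S}2^i$, and let $\mathcal S$ be the set of all $S$ such that $e_S$ is the largest monomial of some non-zero element of $N$. If $x$ has largest monomial $e_S$ and $T\cap S=\emptyset$, then $e_Tx$ has largest monomial $e_{S\cup T}$.

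For each $S\in\mathcal S$ which is minimal under inclusion, choose $x_S\in N$ with largest monomial $e_S$. By the last remark, the largest monomial of any non-zero element of $N$ can be cancelled by subtracting a left multiple of some $x_S$. So the $x_S$ generate $N$. The minimal members of $\mathcal S$ form an antichain, and by Sperner's theorem \cite{Sperner} there are at most $w$ of them.

By induction on $h$, every submodule of $\Lambda^{\oplus h}$, and hence every subquotient, is generated by at most $hw$ elements. Therefore $\dim(\mathfrak m^jH/\mathfrak m^{j+1}H)\leqslant hw$ for $0\leqslant j<D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
Let $D=2d+1$ and $q=3D^2$. We claim that
\begin{equation}\label{eq-step}
h_{m+q}\leqslant 2^{q-1}h_m\qquad\text{whenever } m+q\leqslant\rho.
\end{equation}
Let $\Lambda$ be the exterior algebra over $\F$ on $e_{m+1},\dots,e_{m+q}$, with maximal ideal $\mathfrak m$. Filter $K_{m+q}$ by the subcomplexes $\mathfrak m^jK_{m+q}$. The associated graded complex is $\Lambda\otimes_\F K_m$, with the differential induced by that of $K_m$. This finite filtration gives a spectral sequence
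\[
E_1=\Lambda\otimes_\F H^*(X,K_m)\Longrightarrow H^*(X,K_{m+q}).
\]
The morphisms $e_{m+1},\dots,e_{m+q}$ raise the filtration by one. They therefore act on all pages and commute with the differentials up to sign, and they make $E_1$ a free $\Lambda$-module of rank $h_m$. So $E_\infty$ is a subquotient of $\Lambda^{\oplus h_m}$. It is the associated graded module of $H^*(X,K_{m+q})$, and so it is killed by $\mathfrak m^D$, by Lemma~\ref{lem-nilpotent}. Lemma~\ref{lem-sperner} and the standard inequality $\binom{q}{\lfloor q/2\rfloor}\leqslant2^q\sqrt{2/(\pi q)}$ now give
\[
h_{m+q}\leqslant D\binom{q}{\lfloor q/2\rfloor}h_m\leqslant\sqrt{\frac{2}{3\pi}}\;2^qh_m\leqslant2^{q-1}h_m.
\]
This proves \eqref{eq-step}.

Let $a=\lfloor\rho/q\rfloor$. Combining Lemma~\ref{lem-lower}, \eqref{eq-step} and \eqref{eq-h0}, we find
\[
2^{aq}\leqslant h_{aq}\leqslant2^{a(q-1)}\,b_p(X).
\]
Thus $a\leqslant\log_2b_p(X)$, and $\rho<q(a+1)\leqslant q\log_2(2\,b_p(X))$.
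\end{proof}

\section{Splitting fields of sums of symbols}\label{sec-symbols}

We now check that a sum of generic symbols survives an extension with little ramification. For $i=2$ this is well known; see \cite{TW} and \cite[Section 5]{RS}.

\begin{prop}\label{prop-symbols}
Let $E$ be a valued field which contains a primitive $p$th root of unity and whose value group is non-zero of finite rational rank. Let $i\geqslant2$, and let $t_1,\dots,t_{ir}\in E^\times$ have values spanning a subspace of dimension $ir-c$ in $vE/p$. Define $\beta\in H^i(E,\F_p)$ by the formula \eqref{eq-beta}. Then every finite extension of $E$ over which $\beta$ vanishes has degree at least $p^{r-c}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-admissible}(2), and after taking a compositum, we may assume that $E$ is admissible. Let $L/E$ be finite with $\beta_L=0$. Let $V$ be the $\F_p$-vector space with basis $\varepsilon_1,\dots,\varepsilon_{ir}$, and let $U$ be the kernel of the map $V\to L^\times/L^{\times p}$ which sends $\varepsilon_l$ to $t_l$. By Lemma~\ref{lem-admissible}(1),
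\[
\dim U\leqslant c+\ram(L/E)\leqslant c+\log_p[L:E].
\]
It remains to show that $\dim U\geqslant r$.

The absolute Galois group of $L$ is a free $\Z_p$-module of finite rank, so $H^*(L,\F_p)$ is the exterior algebra on $L^\times/L^{\times p}$. Hence the element
\[
\theta=\sum_{j=0}^{r-1}\varepsilon_{ij+1}\wedge\dots\wedge\varepsilon_{ij+i}
\]
vanishes in $\bigwedge^i(V/U)$. Extend scalars to $\overline{\F}_p$. The subspaces of dimension $\dim U$ with this property form a non-empty closed subset of a Grassmannian. This subset is stable under the diagonal torus of $(\mathrm{SL}_i)^r$, which fixes $\theta$, so by Borel's fixed point theorem it contains a subspace stable under this torus. Since $i\geqslant2$, the weights of the $\varepsilon_l$ are pairwise distinct, and such a subspace is spanned by basis vectors. It must contain a basis vector from each of the $r$ summands of $\theta$.
\end{proof}

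\section{Proofs of Theorems \ref{thm-brauer}, \ref{thm-points} and \ref{thm-towers}}

\begin{proof}[Proof of Theorem~\ref{thm-points}]
The field $F$ is henselian for its standard valuation, with value group $\Z^n$ and residue field $k$. So a $p$-closure $\widetilde F$ of $F$ is admissible. The numbers $d=\dim X$ and $b=b_p(X)$ do not change under extension of the base field. By Proposition~\ref{prop-main}, some point of $X_{\widetilde F}$ has a residue field $E$ carrying a valuation which extends that of $\widetilde F$ and satisfies
\[
\ram(E/\widetilde F)<3(2d+1)^2\log_2(2b).
\]
The field $E$ has transcendence degree at most $d$ over $\widetilde F$, so $vE$ has finite rational rank. Apply Proposition~\ref{prop-closed-point} to an admissible closure of $E$. We obtain a point of $X$ over a finite abelian $p$-extension $\widetilde L/\widetilde F$ whose Galois group has $c$ generators, where
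\[
c<3(2d+1)^2\log_2(2b)+d\leqslant(12d^2+13d+3)\log_2(2b)\leqslant N_p(X).
\]
By Kummer theory, $\widetilde L$ is generated by $p$-power radicals $y_1,\dots,y_c$ of elements of $\widetilde F$. Choose a finite subextension $F'/F$ of $\widetilde F$ which contains these elements and is so large that the point is defined over $L\coloneqq F'(y_1,\dots,y_c)$. Then $[F':F]$ is prime to $p$, and $\Gal(L/F')$ is a subgroup of a product of $c$ cyclic $p$-groups.
\end{proof}

For the other two theorems we move the valuation to the generic point.

\begin{lemma}\label{lem-function-field}
Let $E$ be a valued field whose value group is non-zero of finite rational rank, and let $X$ be a smooth integral $E$-variety. The valuation has an extension to $E(X)$ with $\ram(E(X)/E)<N_p(X)$. Its value group again has finite rational rank.
\end{lemma}

\begin{proof}
Let $\widetilde E$ be an admissible closure of $E$. Proposition~\ref{prop-main} gives a point $x\in X_{\widetilde E}$ and an extension of the valuation to $\widetilde E(x)$ with $\ram(\widetilde E(x)/\widetilde E)<N_p(X)$. Let $M$ be the fraction field of the regular local ring at $x$; it contains $E(X)$. A regular system of parameters defines a valuation on $M$, trivial on $\widetilde E$, with residue field $\widetilde E(x)$ and free abelian value group. Compose it with the valuation on $\widetilde E(x)$. Then $vM/v\widetilde E(x)$ is torsion-free, so $\ram(M/\widetilde E)=\ram(\widetilde E(x)/\widetilde E)$. By \eqref{eq-tower},
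\[
\ram(E(X)/E)\leqslant\ram(M/E)\leqslant\ram(M/\widetilde E)<N_p(X).
\]
The last assertion holds because $E(X)/E$ has finite transcendence degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-brauer}]
Extend the standard valuation of $F$ to $F(X)$ by Lemma~\ref{lem-function-field}. The values of $t_1,\dots,t_{2r}$ form a basis of $vF/p$, so they span a subspace of $vF(X)/p$ of dimension $2r-c$, with $c<N_p(X)$. The chosen root of unity identifies $\Br(F(X))[p]$ with $H^2(F(X),\F_p)$, and the class $\alpha_r$ with the class \eqref{eq-beta} for $i=2$, up to sign. By Proposition~\ref{prop-symbols}, the index of $\alpha_r$ over $F(X)$ is at least $p^{r-c}>p^{r-N_p(X)}$. If $X$ splits $\alpha_r$, this says that $r<N_p(X)$, which is the stated bound on $b_p(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-towers}]
Apply Lemma~\ref{lem-function-field} to $X_1,\dots,X_m$ in turn. By \eqref{eq-tower}, we obtain a valuation on $E_m$ with
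\[
c\coloneqq\ram(E_m/F)<N_p(X_1)+\dots+N_p(X_m).
\]
If $\beta$ vanishes over $E_m$, then Proposition~\ref{prop-symbols}, applied to the trivial extension of $E_m$, gives $r\leqslant c$.
\end{proof}

\begin{rmk}
Lemma~\ref{lem-function-field} does not require $E$ to be henselian. So Theorems~\ref{thm-brauer} and~\ref{thm-towers} hold, with the same proofs, over the rational function fields in the variables $t_l$.

The lemma also applies to other objects detected by valuations. For example, let $p=2$, and let $X$ be a smooth integral variety over $F=k(t_1,\dots,t_n)$. More than $n-N_2(X)$ of the $t_l$ have pairwise distinct values in $vF(X)/2$, and these give an anisotropic subform of the quadratic form $\langle t_1,\dots,t_n\rangle$ over $F(X)$. The Witt index of this form over $F(X)$ is therefore less than $N_2(X)$, whatever the value of $n$.
\end{rmk}

\begin{thebibliography}{ABIM10}

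\bibitem[AP93]{AP} C.~Allday and V.~Puppe, \emph{Cohomological methods in transformation groups}, Cambridge University Press, 1993.

\bibitem[AA21]{AA} B.~Antieau and A.~Auel, \emph{Explicit descent on elliptic curves and splitting Brauer classes}, preprint, 2021.

\bibitem[AAS26]{AAS} B.~Antieau, A.~Auel and F.~Scavia, \emph{Splitting Brauer classes by genus one curves over number fields}, arXiv:2607.26915.

\bibitem[ABIM10]{ABIM} L.~Avramov, R.-O.~Buchweitz, S.~Iyengar and C.~Miller, \emph{Homology of perfect complexes}, Adv. Math. \textbf{223} (2010), 1731--1781.

\bibitem[Cn83]{Carlson} J.~F.~Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra \textbf{85} (1983), 104--143.

\bibitem[Cs83]{Carlsson} G.~Carlsson, \emph{On the homology of finite free $(\Z/2)^n$-complexes}, Invent. Math. \textbf{74} (1983), 139--147.

\bibitem[Co07]{Conrad} B.~Conrad, \emph{Deligne's notes on Nagata compactifications}, J. Ramanujan Math. Soc. \textbf{22} (2007), 205--257.

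\bibitem[dJH12]{dJH} A.~J.~de Jong and W.~Ho, \emph{Genus one curves and Brauer--Severi varieties}, Math. Res. Lett. \textbf{19} (2012), 1357--1359.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[EKM08]{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, American Mathematical Society, 2008.

\bibitem[EP05]{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[HL21]{HL} W.~Ho and M.~Lieblich, \emph{Splitting Brauer classes using the universal Albanese}, Enseign. Math. \textbf{67} (2021), 209--224.

\bibitem[Ku16]{Kuhlmann} F.-V.~Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. Reine Angew. Math. \textbf{719} (2016), 1--43.

\bibitem[MS63]{MS} L.~N.~Mann and J.~C.~Su, \emph{Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. \textbf{106} (1963), 115--126.

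\bibitem[ORS26]{ORS} D.~Ofek, Z.~Reichstein and F.~Scavia, \emph{Finite abelian subgroups of algebraic groups}, arXiv:2608.01595.

\bibitem[Qu71]{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. \textbf{94} (1971), 549--572.

\bibitem[RS26]{RS} Z.~Reichstein and F.~Scavia, \emph{Brauer classes not split by genus one curves}, Invent. Math. (2026), doi:10.1007/s00222-026-01437-1.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem[Sp28]{Sperner} E.~Sperner, \emph{Ein Satz \"uber Untermengen einer endlichen Menge}, Math. Z. \textbf{27} (1928), 544--548.

\bibitem[Te11]{Temkin} M.~Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. \textbf{185} (2011), 1--42.

\bibitem[TW15]{TW} J.-P.~Tignol and A.~R.~Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer, 2015.

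\bibitem[Wa87]{Watanabe} J.~Watanabe, \emph{The Dilworth number of Artinian rings and finite posets with rank function}, Adv. Stud. Pure Math. \textbf{11} (1987), 303--312.

\end{thebibliography}

\end{document}
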